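\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title[Magnetic potentials of Coulomb size]
{Endpoint Strichartz estimates for large magnetic potentials of Coulomb size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We consider the electromagnetic Schr\"odinger equation in dimension
  $n\ge3$ under the scale invariant bounds $|A|\le K|x|^{-1}$ and
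  $|B_\tau|+|V|\le K|x|^{-2}$, where $B_\tau$ is the trapping component
  of the magnetic field and $K$ is arbitrary. A large short range
  magnetic potential with no regularity may be added to $A$. We show
  that all Strichartz estimates, the double endpoint included, hold as
  soon as the Hamiltonian satisfies a Hardy inequality. No homogeneity,
  repulsivity, smallness or gauge condition is needed. For nonnegative
  Hamiltonians the Hardy inequality is also necessary for the double
  endpoint estimate in Lorentz spaces, and the constant $K$ cannot be
  replaced by any function tending to infinity. The proof combines a
  Carleman estimate with a decomposition in magnetic angular frequency,
  each piece of which is treated in its own gauge.
\end{abstract}


\maketitle

\section{Introduction}\label{sec:intro}

Strichartz estimates express the spreading of waves as space-time
integrability, and much of the theory of nonlinear dispersive equations
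rests on them. For constant coefficients they originate in \cite{Str}
and were completed in \cite{GV}, \cite{KT}. In the presence of external
fields one would like to know how large, how rough and how slowly
decaying the fields can be before the estimates are lost.

We study this question for the equation
\begin{equation}\label{eq:schro}
  i\partial_tu=Hu,\qquad H=-\nabla_A^2+V(x),\qquad \nabla_A=\nabla-iA(x),
\end{equation}
where $A:\R^n\to\R^n$, $V:\R^n\to\R$ and $n\ge3$. Write
$L^pL^q=L^p(\R_t;L^q(\R^n_x))$. When $A$ and $V$ vanish, the flow maps
$L^2$ into $L^pL^q$ for every \emph{admissible} couple, that is, for
\begin{equation*}
  \frac2p+\frac nq=\frac n2,\qquad 2\le p\le\infty .
\end{equation*}
The \emph{endpoint} is $(2,2^*)$, where $2^*=\frac{2n}{n-2}$; the
exponent dual to $2^*$ is $2_*=\frac{2n}{n+2}$. The sizes which are
invariant under the scaling of \eqref{eq:schro} are $|A|\sim|x|^{-1}$
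(Coulomb size) and $|V|\sim|x|^{-2}$.

For $A=0$, short range potentials were treated in \cite{RS}. Potentials
of critical size were reached in \cite{BPST}, and in \cite{BM} with the
double endpoint, under a Hardy inequality together with a repulsivity
condition on $\partial_r(rV)$. Counterexamples beyond the critical size
are in \cite{GVV}, \cite{Duy}.

For $A\ne0$, most of the theory concerns short range potentials, which
satisfy at least
\begin{equation}\label{eq:oldsum}
  \sum_{j\in\Z}2^j\sup_{|x|\sim2^j}|A|<\infty .
\end{equation}
Small potentials were studied in \cite{GST}, \cite{DF}. D'Ancona,
Fanelli, Vega and Visciglia \cite{DFVV} obtained the homogeneous
estimates, except for the endpoint in dimension three. They assume
\eqref{eq:oldsum} and its analogue for $V$, the Coulomb gauge, and
smallness of $V_-$, of $(\partial_rV)_+$ and of the trapping component
of the magnetic field. Large potentials were treated, under a spectral
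assumption at zero energy, by Erdo\u gan, Goldberg and Schlag
\cite{EGS1}, \cite{EGS2}, by Goldberg \cite{G} and, with the endpoint,
by D'Ancona \cite{D}; see also \cite{MMT}. Each of these papers requires
some regularity of $A$, and none of them allows $|A|\sim|x|^{-1}$.

The results known to us at Coulomb size concern exactly homogeneous
potentials. For the plane see \cite{FFFP}. For $n\ge3$, Jia and Zhang
\cite{JZ} considered $A=\mathbf A(x/|x|)|x|^{-1}$ and
$V=\mathbf a(x/|x|)|x|^{-2}$, with $\mathbf A,\mathbf a$ smooth and
$x\cdot A=0$. By separation of variables and a parametrix on the sphere
they proved all the estimates except the inhomogeneous double endpoint.
Our purpose is to treat general potentials of critical size, for which
the variables do not separate.

We need some notation. The magnetic field of $A$ is the matrix
$B_{jk}=\partial_jA^k-\partial_kA^j$. Its \emph{trapping component}, in
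the terminology of \cite{FV}, \cite{DFVV}, is the tangential vector field
\begin{equation*}
  B_\tau[A]=\frac x{|x|}B .
\end{equation*}
Derivatives are taken in the sense of distributions on
$\R^n\setminus\{0\}$. We assume that $A=A_c+A_s$, where $A_c,A_s,V$ are
real and measurable, and that for some $K>0$
\begin{gather}
  |x||A_c|+|x|^2|B_\tau[A_c]|+|x|^2|V|\le K,\label{ass:crit}\\
  \sum_{j\in\Z}2^j\|A_s\|_{L^\infty(2^j\le|x|\le2^{j+1})}\le K .
  \label{ass:short}
\end{gather}
The only other assumption is a Hardy inequality: for some $\delta>0$,
\begin{equation}\label{ass:hardy}
  h(f):=\int\bigl(|\nabla_Af|^2+V|f|^2\bigr)dx
  \ge\delta\int\frac{|f|^2}{|x|^2}dx,
  \qquad f\in C_c^\infty(\R^n\setminus\{0\}).
\end{equation}
Since $|A|^2+|V|\lesssim|x|^{-2}$, this and the classical Hardy
inequality give
\begin{equation}\label{eq:coercive}
  h(f)\simeq\|\nabla f\|_{L^2}^2,\qquad f\in H^1(\R^n).
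\end{equation}
We let $H$ be the selfadjoint operator of the closed form $h$ on $H^1$.
Finally, in terms of Lorentz spaces, we set
\begin{equation*}
  S=L^2L^{2^*,2}\subset L^2L^{2^*},\qquad
  S'=L^2L^{2_*,2}\supset L^2L^{2_*}.
\end{equation*}

\begin{theorem}\label{thm:main}
  Let $n\ge3$ and assume \eqref{ass:crit}, \eqref{ass:short},
  \eqref{ass:hardy}. Then for all admissible couples $(p,q)$,
  $(\tilde p,\tilde q)$, endpoints included,
  \begin{equation}\label{eq:strichartz}
    \|e^{-itH}f\|_{L^pL^q}\le C\|f\|_{L^2},\qquad
    \Bigl\|\int_0^te^{-i(t-s)H}F(s)ds\Bigr\|_{L^pL^q}
    \le C\|F\|_{L^{\tilde p'}L^{\tilde q'}} .
  \end{equation}
  Moreover $\|e^{-itH}f\|_S\le C\|f\|_{L^2}$ and
  \begin{equation}\label{eq:double}
    \Bigl\|\int_0^te^{-i(t-s)H}F(s)ds\Bigr\|_{S}\le C\|F\|_{S'} .
  \end{equation}
  The constant $C$ depends only on $n$, $K$ and $\delta$.
\end{theorem}

The following case involves only the sizes of the field $B$ and of $V$.

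\begin{corollary}\label{cor:field}
  Let $n\ge3$, $A\in C^1(\R^n\setminus\{0\};\R^n)$, and suppose that
  for some $K,\delta>0$
  \begin{equation*}
    |x|^2|B(x)|\le K,\qquad
    -\frac{(n-2)^2}4+\delta\le|x|^2V(x)\le K .
  \end{equation*}
  Then the conclusions of Theorem \ref{thm:main} hold for the operator
  obtained by closing the form $h$ from $C_c^\infty(\R^n\setminus\{0\})$.
\end{corollary}

The assumptions are optimal in the following two respects.

\begin{proposition}\label{pro:sharp}
  Let $n\ge3$.

  {\rm(i)} Assume \eqref{ass:crit}, \eqref{ass:short}, and let $H$ be a
  nonnegative selfadjoint operator whose form extends the restriction
  of $h$ to $C_c^\infty(\R^n\setminus\{0\})$. If \eqref{eq:double} holds,
  then \eqref{ass:hardy} holds for some $\delta>0$.

  {\rm(ii)} Let $\Omega:[0,\infty)\to[1,\infty)$ tend to infinity at
  infinity. There is a smooth $A$ with
  $|x||A|+|x|^2|DA|\le\Omega(|x|)$ such that, for $H=-\nabla_A^2$, the
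  first estimate in \eqref{eq:strichartz} fails for all admissible
  $(p,q)\ne(\infty,2)$.
\end{proposition}

Counterexamples with a power loss with respect to Coulomb decay were
found earlier by Fanelli and Garc\'\i a \cite{FG}.

\begin{remark}
  The case $A_c=0$ contains Theorem 1.1 of \cite{DFVV}. Indeed, the
  Kato norm condition imposed there gives
  $\int V_-|f|^2\le a\|\nabla_Af\|_{L^2}^2$ with $a<1$
  (\cite[Lemma 2.3]{DFVV}), and \eqref{ass:hardy} follows from the
  diamagnetic and Hardy inequalities. Thus the conditions of
  \cite{DFVV} on $B_\tau$, on $\partial_rV$ and on $\dive A$ can simply
  be deleted, as can the regularity of the potentials and the dyadic
  summability of $|x|^2V$. The estimate in $L^2L^6$ then holds for $n=3$
  as well.
\end{remark}

\begin{remark}
  The potentials of \cite{JZ} have $B_\tau=0$, and the positivity of
  the angular operator assumed there is \eqref{ass:hardy}. For such
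  potentials Theorem \ref{thm:main} gives the double endpoint, which
  was left open in \cite{JZ}, and needs only
  $\mathbf A,\mathbf a\in L^\infty(\Sp)$. Even for $A=0$ the theorem
  appears to be new: for potentials bounded by $K|x|^{-2}$ it removes
  the repulsivity condition of \cite{BPST}, \cite{BM}.
\end{remark}

\begin{remark}
  If $A_c=0$ and $|x|^2V\to0$ at the origin and at infinity, then
  $h(f)-\|\nabla f\|_{L^2}^2$ is a compact form on $\dot H^1$. In that
  case \eqref{ass:hardy} means that $h\ge0$ and that $Hf=0$ has no
  nonzero solution in $\dot H^1$, so it is the natural substitute for
  the usual condition at zero energy. As in \cite{DFVV}, \cite{D},
  \cite{JZ}, our operators are nonnegative. We do not consider negative
  eigenvalues, which are projected away in \cite{EGS2}, \cite{G}.
\end{remark}

The first step of the proof is a smoothing estimate. Our assumptions
are scale invariant, so one range of energies is enough. We may and do
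assume $\delta\le1/4$, and we put
\begin{equation*}
  \lambda=i\partial_t,\qquad z=\lambda+i\ep,\qquad
  \lambda_0=\delta/64,\qquad I=[\lambda_0,2\lambda_0].
\end{equation*}
We call a function $F(t,x)$ \emph{localized} if $F=\mathbf 1_I(\lambda)F$.
On localized functions $\lambda$ acts as convolution in $t$ with a
Schwartz function, so it is bounded in all the norms below. With
$\nabla^\tau$ denoting the tangential part of the gradient, let
\begin{gather*}
  \|u\|_X^2=\sup_{R\ge1}\frac1R\iint_{|x|\le R}(|u|^2+|\nabla u|^2)\,dxdt
  +\iint_{|x|\ge1}\frac{|\nabla^\tau u|^2}{|x|}\,dxdt,\\
  \|F\|_N=\|F\|_{L^2H^1}+\|F\|_{S'}+\|\nabla F\|_{S'} .
\end{gather*}

\begin{theorem}\label{thm:smooth}
  Under the assumptions of Theorem \ref{thm:main}, let $0<|\ep|\le1$,
  let $F\in N$ be localized and let $u=(H-z)^{-1}F$. Then
  \begin{equation}\label{eq:smooth}
    \|u\|_X^2+|\ep|\,\|u\|_{L^2H^1}^2
    \le C(n,K,\delta)\,\|F\|_N\bigl(\|F\|_N+\|u\|_S\bigr).
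  \end{equation}
\end{theorem}

The proof, in Section \ref{sec:smooth}, uses the spherical energy
approach to Carleman estimates of \cite{CV}, \cite{Dat} (see also
\cite{RT}), with slowly varying weights as in \cite{MMT}. Carleman
estimates were used to absorb large rough short range magnetic
potentials, away from zero energy, in \cite{Vo}, \cite{MPS},
\cite{LSV}. Here the Hardy inequality controls the solution within a
wavelength of the origin, and this is what makes the estimate uniform
over all scales. The use of time frequencies, which commute with rough
potentials, comes from \cite{G}.

The usual passage from smoothing to Strichartz estimates (\cite{RS},
\cite{DFVV}) treats $A\cdot\nabla u$ as a source term. For $A=A_c$ the
resulting sum over dyadic shells diverges. The radial gauge is no cure,
since in that gauge $|x||A|$ may grow logarithmically. Our remedy is
based on the fact that a wave with unit energy and angular frequency
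$\mu$ stays in the region $|x|\gtrsim\mu$. In the radial gauge
\emph{normalized at $|x|\sim\mu$}, the shell $|x|\sim R$ contributes
only $(\mu/R)(1+\log(R/\mu))$, which is summable. In Section
\ref{sec:main} we therefore decompose $u$ by means of the magnetic
Laplacians of the spheres $|x|=r$, and use a different gauge for each
piece. Corollary \ref{cor:field} and Proposition \ref{pro:sharp} are
proved in Section \ref{sec:last}.

\section{Proof of Theorem \ref{thm:smooth}}\label{sec:smooth}

Implicit constants depend only on $n,K,\delta$. We use freely H\"older's
inequality in Lorentz spaces, the fact that $|x|^{-1}\in L^{n,\infty}$,
and the embedding $\dot H^1\subset L^{2^*,2}$. We write $x=r\omega$ with
$\omega\in\Sp$, and a prime denotes $\partial_r$. We set
$\nabla_c=\nabla-iA_c$ and $H_c=-\nabla_c^2$. By the diamagnetic and
Hardy inequalities, $\|\nabla_cf\|_{L^2}\simeq\|\nabla f\|_{L^2}$.

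Fix a smooth nonincreasing function $\eta$ which equals $1$ near
$(-\infty,1]$ and $0$ on $[2,\infty)$, and let $\chi=1-\eta(r)$. Fix also
$0\le\theta\in C_c^\infty(1,2)$ with integral $1$, and let
$\theta_\mu(r)=\mu^{-1}\theta(r/\mu)$. We first construct the gauges.

\begin{lemma}\label{lem:gauge}
  For each $\mu\ge1$ there is a real, locally Lipschitz function
  $\Phi_\mu$ on $\R^n\setminus\{0\}$ such that
  $a_\mu(r,\omega):=r(A_c-\nabla\Phi_\mu)(r\omega)$ is tangent to $\Sp$ and
  \begin{equation}\label{eq:amu}
    |a_\mu|\le K\bigl(2+|\log(r/\mu)|\bigr),\qquad
    |\partial_ra_\mu|\le K/r .
  \end{equation}
  The difference $\Phi_\mu-\Phi_1$ does not depend on $r$.
\end{lemma}

\begin{proof}
  Let $\alpha=A_c\cdot\omega$ and $a=r(A_c-\alpha\omega)$. In polar
  coordinates the definition of $B_\tau$ reads
  \begin{equation}\label{eq:polarB}
    \partial_ra-\nabla_\omega\alpha=rB_\tau=:\mathsf b,
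    \qquad|\mathsf b|\le K/r .
  \end{equation}
  Define
  $\Phi_\mu(r,\omega)=\int\theta_\mu(s)\int_s^r\alpha(s_1,\omega)\,ds_1ds$.
  Then $\partial_r\Phi_\mu=\alpha$, and $\int\theta_\mu\Phi_\mu\,dr=0$ by
  antisymmetry in $(r,s)$. So the distribution
  $a_\mu=a-\nabla_\omega\Phi_\mu$ satisfies $\partial_ra_\mu=\mathsf b$
  and $\int\theta_\mu a_\mu\,dr=\int\theta_\mu a\,dr$. Hence
  \begin{equation*}
    a_\mu(r)=\int\theta_\mu(s)\Bigl(a(s)+\int_s^r\mathsf b(s_1)\,ds_1\Bigr)ds .
  \end{equation*}
  This gives \eqref{eq:amu}, and shows that $\nabla_\omega\Phi_\mu$ is
  locally bounded.
\end{proof}

Let $\HH$ be the space of localized functions in $L^2(\R\times\Sp)$.
Its norm and scalar product are written $\|\cdot\|$ and
$\langle\cdot,\cdot\rangle$. On $\HH$ the operator $\lambda$ is
selfadjoint, with $\lambda_0\le\lambda\le2\lambda_0$, and it commutes
with every operator acting on $\omega$ alone. For a bounded real tangent
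field $a$ on $\Sp$, let $L_a\ge0$ be the operator of the form
$\int_{\Sp}|(\nabla_\omega-ia)\phi|^2$ on $H^1(\Sp)$. We set
\begin{equation*}
  L=L(r)=L_{a_1(r)},\qquad
  \ell(\phi)=\|(\nabla_\omega-ia_1(r))\phi\|^2,\qquad
  f^\sharp=r^{\frac{n-1}2}e^{-i\Phi_1}f,
\end{equation*}
and regard $f^\sharp$ as a function of $r$ with values in $\HH$. With
$c_n=(n-1)(n-3)/4$ we have, in the weak sense,
\begin{equation}\label{eq:polarH}
  (H_cf)^\sharp=-(f^\sharp)''+r^{-2}(L+c_n)f^\sharp .
\end{equation}
By \eqref{eq:amu}, the derivative $\dot\ell(\phi)$ of $\ell(\phi)$ in
$r$, with $\phi$ held fixed, satisfies
\begin{equation}\label{eq:elldot}
  |\dot\ell(\phi)|\le2Kr^{-1}\ell(\phi)^{1/2}\|\phi\| .
\end{equation}

Next we choose the weights. Fix an integer $k\ge0$; no constant will
depend on it. For $r\ge1$ let
\begin{gather*}
  \kappa(r)=\frac1r\sum_{j\ge0}\kappa_j\min\Bigl(\frac r{2^j},\frac{2^j}r\Bigr)^{1/2},\\
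  3\kappa_j=K^{-1}2^j\|A_s\|_{L^\infty(2^j\le|x|\le2^{j+1})}
  +\mathbf 1_{j=0}+\mathbf 1_{j=k}.
\end{gather*}
Since $\sum\kappa_j\le1$, we have
\begin{equation}\label{eq:kappa}
  r^{-3/2}+|A_s|\lesssim\kappa\le\frac1r,\qquad
  |\kappa'|\le\frac{2\kappa}r,\qquad\int_1^\infty\kappa\,dr\le4,
\end{equation}
and $\kappa\gtrsim2^{-k}$ on $[2^k,2^{k+1}]$. Given a large parameter
$\sigma\ge2$, put $R_0=\sigma^8$ and
\begin{gather*}
  \psi=\sigma\max\bigl\{r^{-1/4}\min(1,R_0/r),\,\kappa\bigr\},\qquad
  \gamma=\max\bigl\{r^{-1}\min(1,R_0/r),\,\kappa\bigr\},\\
  \varphi=\int_1^r\psi,\qquad m=\exp\int_1^r\gamma,\qquad
  \varrho=me^{2\varphi},\qquad\nu=1+\psi .
\end{gather*}
All these functions are bounded by a constant $C_\sigma$. Dependence on
$\sigma$ will always be displayed in this way. Clearly
\begin{equation}\label{eq:w1}
  \sigma\kappa\le\psi,\qquad|\psi'|\le2\psi/r,\qquad\kappa\le\gamma\le1/r .
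\end{equation}
Moreover, for $\sigma$ large,
\begin{equation}\label{eq:w2}
  \gamma(\lambda_0+\psi^2)+2\psi\psi'\ge\tfrac12\gamma(\lambda_0+\psi^2),
  \qquad r^{-2}\nu\lesssim\sigma^{-1}\gamma\nu^2 .
\end{equation}
To check the first inequality, note that for $r<R_0$ we have
$\psi=\sigma r^{-1/4}$ and $\gamma=1/r$, so that
$2\psi\psi'=-\gamma\psi^2/2$. For $r>R_0$ we have instead
\begin{equation*}
  2\psi|\psi'|\le4\sigma^2\max\{R_0^2r^{-7/2},\kappa^2/r\}
  \le4\sigma^2R_0^{-1/2}\gamma=4\sigma^{-2}\gamma .
\end{equation*}
The second inequality follows from $\gamma\gtrsim r^{-3/2}$ and
$r^{1/2}\nu\ge\sigma$.

The Carleman estimate controls the quantity
\begin{equation*}
  \JJ(y)=\iint_{r>1}\varrho\Bigl[\kappa\bigl(\nu^2|y|^2+|\nabla_cy|^2\bigr)
  +\frac{|\nabla_c^\tau y|^2}r\Bigr]dxdt .
\end{equation*}

\begin{proposition}\label{pro:carleman}
  Let $\sigma\ge\sigma_0(n,K,\delta)$. Let $y\in L^2H^1$ vanish near
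  $\{r\le1\}$ and satisfy $(H_c-z)y=f+f_0$, where $f\in N$,
  $f_0\in L^2L^2$, and $y,f,f_0$ are localized. Then
  \begin{equation*}
    \JJ(y)\le C\iint_{r>1}\frac\varrho\psi|f_0|^2\,dxdt
    +C_\sigma\bigl(|\ep|\,\|y\|_{L^2H^1}^2+\|f\|_N\|y\|_S\bigr).
  \end{equation*}
\end{proposition}

\begin{proof}
  Put $w=e^\varphi y^\sharp$ and $g=(f+f_0)^\sharp$. By \eqref{eq:polarH},
  \begin{equation*}
    w''=2\psi w'+\bigl(\psi'-\psi^2+r^{-2}(L+c_n)-z\bigr)w-e^\varphi g .
  \end{equation*}
  Although $a_1$ is rough in $\omega$, it is locally Lipschitz in $r$
  with values in $L^\infty(\Sp)$. The difference quotients in $r$ of
  $y^\sharp$ therefore solve elliptic equations of the form
  \eqref{eq:polarH}, with right sides bounded in $L^2_tH^{-1}_{loc}$.
  By Caccioppoli's inequality they are bounded in $L^2_tH^1_{loc}$. Thus
  $w''$ and $\nabla_\omega w'$ are square integrable, locally in $r$. It
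  follows that
  \begin{equation*}
    E(r)=\|w'\|^2+\langle(\lambda+\psi^2)w,w\rangle-r^{-2}\ell(w)
  \end{equation*}
  is locally absolutely continuous, and the equation gives
  \begin{align*}
    E'+\gamma E={}&(4\psi+\gamma)\|w'\|^2
    +\bigl\langle\bigl(\gamma(\lambda+\psi^2)+2\psi\psi'\bigr)w,w\bigr\rangle
    +\Bigl(\frac2r-\gamma\Bigr)\frac{\ell(w)}{r^2}\\
    &-r^{-2}\dot\ell(w)
    +2\re\bigl\langle(\psi'+c_nr^{-2}-i\ep)w-e^\varphi g,w'\bigr\rangle .
  \end{align*}
  By \eqref{eq:elldot}, \eqref{eq:kappa} and \eqref{eq:w1},
  \begin{align*}
    r^{-2}|\dot\ell(w)|&\le\tfrac12r^{-3}\ell(w)+2K^2r^{-3}\|w\|^2,\\
    2|\psi'|\,\|w\|\|w'\|&\le2\psi\|w'\|^2+2\psi r^{-2}\|w\|^2,\\
    2c_nr^{-2}\|w\|\|w'\|&\le\gamma\|w'\|^2+Cr^{-5/2}\|w\|^2 .
  \end{align*}
  The three terms in $\|w\|^2$ add up to $O(r^{-2}\nu)\|w\|^2$. By
  \eqref{eq:w2} they can be absorbed for large $\sigma$, and we obtain
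  \begin{align*}
    m^{-1}(mE)'\ge{}&2\psi\|w'\|^2+\tfrac14\gamma(\lambda_0+\psi^2)\|w\|^2
    +\tfrac12r^{-3}\ell(w)\\
    &-2|\ep|\,\|w\|\|w'\|-2\re\langle e^\varphi g,w'\rangle .
  \end{align*}
  The function $mE$ vanishes near $r=1$. It is integrable on
  $(1,\infty)$, so it tends to zero along some sequence $r\to\infty$. We
  multiply by $m$, integrate, and use
  $2me^\varphi\|f_0^\sharp\|\|w'\|\le m\psi\|w'\|^2+\varrho\psi^{-1}\|f_0^\sharp\|^2$.
  The result is
  \begin{multline*}
    \int_1^\infty m\bigl(\psi\|w'\|^2+\gamma\nu^2\|w\|^2+r^{-3}\ell(w)\bigr)dr\\
    \lesssim\iint_{r>1}\frac\varrho\psi|f_0|^2
    +C_\sigma|\ep|\,\|y\|_{L^2H^1}^2
    +\Bigl|\int_1^\infty\langle me^\varphi f^\sharp,w'\rangle dr\Bigr| .
  \end{multline*}
  The left side is $\gtrsim\JJ(y)$, because
  $\kappa\le\min(\psi,\gamma,1/r)$ and
  $e^\varphi(\omega\cdot\nabla_cy)^\sharp=w'-(\psi+\frac{n-1}{2r})w$.
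  After an integration by parts, the last term is at most
  $C_\sigma\iint(|f|+|\nabla f|)|y|\le C_\sigma\|f\|_N\|y\|_S$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:smooth}]
  Let $M^2=\|F\|_N(\|F\|_N+\|u\|_S)$. Since $\ep\ne0$, the function $u$
  belongs to $L^2H^1$, so $M$ and $\JJ(u)$ are finite. Pairing the
  equation with $u$ we get
  \begin{equation}\label{eq:energy}
    |\ep|\,\|u\|_{L^2L^2}^2\le|(F,u)|,\qquad
    \int h(u)\,dt\le(\lambda u,u)+|(F,u)|,
  \end{equation}
  where $(\cdot,\cdot)$ is the space-time scalar product. By
  \eqref{eq:coercive} this gives $|\ep|\,\|u\|_{L^2H^1}^2\lesssim M^2$.

  We begin near the origin. Let $\chi_0=\eta(r-2)$, which is $1$ for
  $r\le3$ and $0$ for $r\ge4$. Pairing the equation with $\chi_0^2u$ and
  taking real parts, we find
  \begin{equation*}
    \int h(\chi_0u)\,dt=(\lambda\chi_0u,\chi_0u)
    +\iint|\nabla\chi_0|^2|u|^2+\re(\chi_0F,\chi_0u).
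  \end{equation*}
  Since $\lambda\le\delta/32$, by \eqref{ass:hardy} the first term on the
  right is at most half of the left side. Hence
  \begin{equation}\label{eq:interior}
    \iint_{r\le3}(|u|^2+|\nabla u|^2)\lesssim\iint_{3\le r\le4}|u|^2+M^2 .
  \end{equation}
  On $[1,4]$ we have $\kappa\simeq1$ and $\nu\simeq\sigma$. As $\varrho$
  is increasing, \eqref{eq:interior} implies
  \begin{equation}\label{eq:Jchi}
    \JJ(u)\le C\JJ(\chi u)+C_\sigma M^2 .
  \end{equation}

  In the exterior region we expand
  \begin{equation*}
    Hu=H_cu+i\nabla_c\cdot(A_su)+iA_s\cdot\nabla_cu+(|A_s|^2+V)u .
  \end{equation*}
  The second term need not be in $L^2$, and we remove it with an
  elliptic corrector. Let $\beta=\nu(\varrho/\psi)^{1/2}$, and extend
  $\nu$ and $\beta$ continuously by constants to $r\le1$. By
  \eqref{eq:w1}, $|\beta'|\le4\nu\beta$. Let $\zeta\in L^2H^1$ be the
  solution, given at each time by the Lax--Milgram lemma, of
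  \begin{equation}\label{eq:zeta}
    (H_c+64\nu^2)\zeta=-i\nabla_c\cdot(\mathbf 1_{r>1}A_su).
  \end{equation}
  It is localized, and
  \begin{equation}\label{eq:zeta0}
    \|\zeta\|_S\lesssim\|\zeta\|_{L^2H^1}
    \lesssim\|\mathbf 1_{r>1}r^{-1}u\|_{L^2L^2}
    \lesssim\min\{\|u\|_{L^2L^2},\|u\|_S\}.
  \end{equation}
  Pair \eqref{eq:zeta} with $\beta_j^2\zeta$, where
  $\beta_j=\min(\beta,j)$, and observe that
  \begin{equation*}
    2\beta_j|\beta_j'||\zeta||\nabla_c\zeta|
    \le\tfrac12\beta_j^2\bigl(|\nabla_c\zeta|^2+64\nu^2|\zeta|^2\bigr).
  \end{equation*}
  Applying Cauchy--Schwarz to the source and letting $j\to\infty$, we get
  \begin{equation}\label{eq:zeta1}
    \iint\beta^2\bigl(|\nabla_c\zeta|^2+\nu^2|\zeta|^2\bigr)
    \lesssim\iint_{r>1}\varrho\,\nu^2\frac{\kappa^2}\psi|u|^2
    \le\sigma^{-1}\JJ(u).
  \end{equation}
  In particular $\JJ(\chi\zeta)\lesssim\sigma^{-1}\JJ(u)$, because
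  $\beta^2\ge\varrho$.

  The function $y=\chi(u-\zeta)$ solves $(H_c-z)y=\chi F+f_0$, where
  \begin{equation*}
    f_0=\chi\bigl[(64\nu^2+z)\zeta-iA_s\cdot\nabla_cu-(|A_s|^2+V)u\bigr]
    +[H_c,\chi](u-\zeta).
  \end{equation*}
  The commutator is supported in $1\le r\le2$, so \eqref{eq:kappa} gives
  \begin{equation*}
    |f_0|\lesssim\kappa(|u|+|\nabla_cu|)+\nu^2|\zeta|+|z\zeta|+|\nabla_c\zeta| .
  \end{equation*}
  By $\sigma\kappa\le\psi$ and \eqref{eq:zeta1} we deduce
  $\iint\varrho\psi^{-1}|f_0|^2\lesssim\sigma^{-1}\JJ(u)$. Now Proposition
  \ref{pro:carleman}, \eqref{eq:Jchi} and \eqref{eq:zeta0} yield
  \begin{equation*}
    \JJ(u)\le C\sigma^{-1}\JJ(u)+C_\sigma M^2 .
  \end{equation*}
  We fix $\sigma=\sigma(n,K,\delta)$ large and conclude that
  $\JJ(u)\lesssim M^2$. Recall that $\varrho\ge1$, that
  $\kappa\gtrsim2^{-k}$ on $[2^k,2^{k+1}]$, and that $k$ is arbitrary.
  Together with \eqref{eq:interior} and $|A_c|\le K/r$, this proves
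  $\|u\|_X\lesssim M$.
\end{proof}

\section{Proof of the Strichartz estimates}\label{sec:main}

We start from the sphere. For dyadic $\mu=1,2,4,\dots$ define
\begin{equation*}
  Q_1=\eta(\sqrt L),\qquad
  Q_\mu=\eta(\sqrt L/\mu)-\eta(2\sqrt L/\mu)\quad(\mu\ge2).
\end{equation*}
These operators depend on $r$. They are nonnegative and sum to the
identity. On the range of $Q_\mu$ we have $\sqrt L\le2\mu$, and also
$\sqrt L\ge\mu/2$ if $\mu\ge2$.

\begin{lemma}\label{lem:sphere}
  Let $a,\tilde a$ be bounded real tangent fields on $\Sp$.

  {\rm(i)} For $G\in C_c^\infty(\R)$ and $\mu\ge1$,
  \begin{equation*}
    \bigl\|(1+\mu^{-2}L_{\tilde a})^{1/2}
    \bigl[G(\mu^{-2}L_a)-G(\mu^{-2}L_{\tilde a})\bigr]\bigr\|_{L^2\to L^2}
    \le C_G\,\mu^{-1}\|a-\tilde a\|_{L^\infty}.
  \end{equation*}

  {\rm(ii)} If $|s^jG^{(j)}(s)|\le1$ for $s\ge0$ and $0\le j\le n$, then
  $G(L_a)$ is bounded on $L^p(\Sp)$ for $1<p<\infty$, with a bound
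  depending only on $n,p$.
\end{lemma}

\begin{proof}
  (i) Write $D=\nabla_\omega-ia$ and $\tilde D=\nabla_\omega-i\tilde a$.
  In $L^2(\Sp)$ we have
  $(\tilde D\phi,\tilde D\phi_1)-(D\phi,D\phi_1)
  =((\tilde D-D)\phi,\tilde D\phi_1)+(D\phi,(\tilde D-D)\phi_1)$, so that
  \begin{equation}\label{eq:formdiff}
    |((L_{\tilde a}-L_a)\phi,\phi_1)|\le\|a-\tilde a\|_{L^\infty}
    \bigl(\|\phi\|_{2}\|L_{\tilde a}^{1/2}\phi_1\|_{2}
    +\|L_a^{1/2}\phi\|_{2}\|\phi_1\|_{2}\bigr).
  \end{equation}
  Let $\mathcal R_a=(\mu^{-2}L_a-\xi)^{-1}$, with $\xi\notin\R$ in a
  bounded set. Then $(1+\mu^{-2}L_a)\mathcal R_a$ has norm
  $O(|\operatorname{Im}\xi|^{-1})$, and
  $\mathcal R_a-\mathcal R_{\tilde a}
  =\mu^{-2}\mathcal R_{\tilde a}(L_{\tilde a}-L_a)\mathcal R_a$.
  By \eqref{eq:formdiff},
  \begin{equation*}
    \|(1+\mu^{-2}L_{\tilde a})^{1/2}(\mathcal R_a-\mathcal R_{\tilde a})\|_{L^2\to L^2}
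    \le C\mu^{-1}\|a-\tilde a\|_{L^\infty}|\operatorname{Im}\xi|^{-2}.
  \end{equation*}
  We insert this in the Helffer--Sj\"ostrand formula
  $G(\mu^{-2}L_a)=\frac1\pi\int_{\mathbb C}\bar\partial\tilde G(\xi)\,\mathcal R_a$
  (see \cite[Section 2.2]{Dav}), where $\tilde G$ is a compactly
  supported extension of $G$ with
  $|\bar\partial\tilde G|\le C_G|\operatorname{Im}\xi|^2$.

  (ii) As in \cite{DFVV}, we pass through the heat kernel. The
  diamagnetic inequality $|e^{-tL_a}\phi|\le e^{-tL_0}|\phi|$ holds for
  smooth $a$ by \cite{HSU}, and for bounded $a$ by approximation. By
  \cite{LY}, the kernel of $e^{-tL_a}$ is therefore at most
  $C|B(\omega,\sqrt t)|^{-1}e^{-c\,d(\omega,\omega_1)^2/t}$ for all $t>0$,
  with $C,c$ independent of $a$. By \cite[Theorem 3.1]{DOS}, a
  nonnegative selfadjoint operator with such a bound on a doubling space
  of dimension $d$ obeys the Mikhlin multiplier theorem with more than
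  $d/2$ derivatives. The constants there depend only on $p$ and on the
  doubling and Gaussian constants.
\end{proof}

By part (i) and \eqref{eq:amu}, $Q_\mu$ is locally Lipschitz in $r$ in
operator norm. It is thus strongly differentiable almost everywhere, and
\begin{equation}\label{eq:Qprime}
  \|Q_\mu'\|\lesssim(\mu r)^{-1}.
\end{equation}

For a function $y(r)$ with values in $\HH$, we write $\|y\|_S$ and
$\|y\|_{S'}$ for the norms of $r^{-(n-1)/2}y$. By part (ii), a family of
Mikhlin multipliers of $L(r)$ with uniform constants is bounded on
$L^2L^p$ for $1<p<\infty$. It is then bounded on $S$ and $S'$, since
$(L^2(E_0),L^2(E_1))_{\vartheta,2}=L^2((E_0,E_1)_{\vartheta,2})$. We also
have
\begin{equation}\label{eq:LP}
  \sum_\mu\|Q_\mu f\|_{S'}^2\lesssim\|f\|_{S'}^2,\qquad
  \Bigl\|\sum_\mu Q_\mu f_\mu\Bigr\|_S^2\lesssim\sum_\mu\|f_\mu\|_S^2 .
\end{equation}
Indeed, the operators $\sum\pm Q_\mu$ are uniformly bounded on $L^2L^p$.
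Khintchine's and Minkowski's inequalities then give the first bound with
$L^2L^p$, $1<p\le2$, in place of $S'$. Real interpolation gives it for
$S'$, and the second bound is its dual.

The same argument proves \eqref{eq:LP} for the time frequency
projections $\mathbf 1_{2^jI}(\lambda)$, $j\in\Z$, and the boundedness of
$\mathbf 1_{(-\infty,0]}(\lambda)$ on $S'$. Here one uses the vector
valued Littlewood--Paley theorem \cite{Bo}: sums with arbitrary signs of
the Fourier projections onto dyadic intervals are uniformly bounded on
$L^2(\R;L^p)$, $1<p<\infty$.

About the free flow we need only the Lorentz space form of the endpoint
theorem of Keel and Tao \cite[Theorem 10.1]{KT}. It states that the
operators $F\mapsto\int_{\pm(t-s)>0}e^{i(t-s)\Delta}F(s)ds$ are bounded
from $S'$ to $S$. For any selfadjoint $H$ we have
\begin{equation}\label{eq:retarded}
  (H-z)^{-1}F=\pm i\int_{\pm(t-s)>0}e^{-i(t-s)H}e^{-|\ep||t-s|}F(s)\,ds,
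  \qquad\pm\ep>0 .
\end{equation}
Since $e^{-|\ep||t|}$ is the Fourier transform of a probability measure,
it follows that
\begin{equation}\label{eq:KT}
  \|(-\Delta-z)^{-1}F\|_S\lesssim\|F\|_{S'},\qquad\ep\ne0 .
\end{equation}

Sources in $S'$ are reduced to sources in $N$ by the identity
\begin{equation}\label{eq:resid}
  (H-z)^{-1}G=f+(H-z)^{-1}(1+z)f,\qquad f=(H+1)^{-1}G,
\end{equation}
together with the next lemma.

\begin{lemma}\label{lem:N}
  We have $\|(H+1)^{-1}G\|_N\lesssim\|G\|_{S'}$.
\end{lemma}

\begin{proof}
  We work at a fixed time. By \eqref{eq:coercive}, $f=(H+1)^{-1}G$
  satisfies $\|f\|_{H^1}\lesssim\|G\|_{L^{2_*,2}}$. Moreover
  \begin{equation*}
    f=(1-\Delta)^{-1}\bigl[G-i\dive(Af)-iA\cdot\nabla f-(|A|^2+V)f\bigr].
  \end{equation*}
  The functions $Af$, $A\cdot\nabla f$ and $(|A|^2+V)f$ are bounded by
  $C|x|^{-1}(|f|+|\nabla f|+|f|/|x|)$. Their $L^{2_*,2}$ norms are
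  therefore $\lesssim\|f\|_{H^1}$. It remains to recall that derivatives
  of order at most two of $(1-\Delta)^{-1}$ are bounded on $L^{2_*,2}$.
\end{proof}

We can now derive a form of the mixed smoothing--Strichartz estimate for
the free equation, which is due to \cite{RV}, \cite{IK}.

\begin{lemma}\label{lem:free}
  Let $0<|\ep|\le1$ and let $U\in L^2H^1$ be localized. Suppose that
  \begin{equation*}
    |((-\Delta-z)U,\phi)|\le D\bigl(\|\phi\|_S+\|\phi\|_X\bigr)
  \end{equation*}
  for all localized $\phi\in L^2H^1$. Then $\|U\|_S\lesssim D$.
\end{lemma}

\begin{proof}
  Since $\mathbf 1_I(\lambda)$ is bounded on $S'$, it suffices to
  estimate $(U,G)$ for localized $G\in S'\cap L^2L^2$. Let
  $\phi=(-\Delta-\lambda+i\ep)^{-1}G$, so that
  $(U,G)=((-\Delta-z)U,\phi)$. By \eqref{eq:KT},
  $\|\phi\|_S\lesssim\|G\|_{S'}$. Next apply \eqref{eq:resid}, Lemma
  \ref{lem:N} and Theorem \ref{thm:smooth} to $H=-\Delta$, with $-\ep$
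  in place of $\ep$. The $S$ norm on the right of \eqref{eq:smooth} is
  controlled by \eqref{eq:KT}, and we get $\|\phi\|_X\lesssim\|G\|_{S'}$.
\end{proof}

The core of the proof is the following estimate.

\begin{proposition}\label{pro:core}
  In the setting of Theorem \ref{thm:smooth}, $\|u\|_S\lesssim\|F\|_N$.
\end{proposition}

As before let $M^2=\|F\|_N(\|F\|_N+\|u\|_S)<\infty$. It is enough to
prove that $\|u\|_S\lesssim M$. Put $v=u^\sharp$, $g=F^\sharp$ and
\begin{equation*}
  \EE(r)=\|v\|^2+\|v'\|^2+r^{-2}\ell(v).
\end{equation*}
From now on $R\ge1$ denotes a dyadic number. Theorem \ref{thm:smooth} gives
\begin{equation}\label{eq:known}
  \sup_{R}\frac1R\int_R^{2R}\EE\,dr
  +\int_1^\infty\Bigl(\frac{\ell(v)}{r^3}+\frac{\EE}{r^2}
  +|\ep|\EE+\|g\|^2\Bigr)dr\lesssim M^2 .
\end{equation}

We write the equation as a first order system on $r>1$. Let
$\alpha=A_s\cdot\omega$ and $a_s=r(A_s-\alpha\omega)$, and let $\kappa$
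be as in \eqref{eq:kappa}, with $k=0$. Defining $w=v'-i\alpha v$, we
have in the weak sense
\begin{equation}\label{eq:system}
  v'=w+i\alpha v,\qquad w'=(r^{-2}L-z)v-g+e,
\end{equation}
where $e=i\alpha w+r^{-2}(L_{a_1+a_s}-L+c_n)v+Vv$. Since
$|\alpha|+r^{-1}|a_s|+r^{-2}\lesssim\kappa\le1$, we see from
\eqref{eq:formdiff} that
\begin{equation}\label{eq:e}
  \|\alpha v\|+\|(1+r^{-2}L)^{-1/2}e\|\lesssim\kappa\,\EE^{1/2}.
\end{equation}
For $\mu\ge2$ let $v_\mu=Q_\mu v$ and $w_\mu=Q_\mu w$. Testing
\eqref{eq:system} with functions of the form $Q_\mu(r)\phi(r)$, we obtain
\begin{equation}\label{eq:systemmu}
  v_\mu'=w_\mu+s_\mu,\qquad
  w_\mu'=(r^{-2}L-z)v_\mu-Q_\mu g+\tilde s_\mu,
\end{equation}
with $s_\mu=Q_\mu'v+iQ_\mu\alpha v$ and $\tilde s_\mu=Q_\mu'w+Q_\mu e$. In
particular $v_\mu$ and $w_\mu$ are locally absolutely continuous with
values in $\HH$. We shall use \eqref{eq:systemmu} for
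$\mu\le r\le2\mu^5$, and accordingly we define
\begin{gather*}
  \|f\|_{(\mu)}=\sum_{\mu\le R\le\mu^5}\Bigl(R\int_R^{2R}\|f\|^2dr\Bigr)^{1/2},\\
  b_\mu=\|s_\mu\|_{(\mu)}+\|\tilde s_\mu\|_{(\mu)}
  +\Bigl(\int_1^\infty r^{-3}\ell(v_\mu)\,dr\Bigr)^{1/2},\\
  d_\mu^2=\max_{\mu\le R\le\mu^5}\frac1R\int_R^{2R}
  \bigl(\|v_\mu\|^2+\|w_\mu\|^2\bigr)dr .
\end{gather*}
The point of the next lemma is that the maximum over $R$ is taken before
summing over $\mu$.

\begin{lemma}\label{lem:flux}
  We have $\sum_{\mu\ge2}(b_\mu^2+d_\mu^2)\lesssim M^2$.
\end{lemma}

\begin{proof}
  By \eqref{eq:Qprime} and \eqref{eq:known}, the terms containing
  $Q_\mu'$ contribute $O(M\mu^{-1}\log\mu)$ to $b_\mu$. By \eqref{eq:e}
  and $\sum Q_\mu^2\le1$,
  \begin{equation*}
    \sum_{\mu\le r}\bigl(\|Q_\mu\alpha v\|^2+\|Q_\mu e\|^2\bigr)
    \lesssim\kappa^2\EE .
  \end{equation*}
  By Minkowski's inequality, the contribution of these terms to the
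  $\ell^2$ norm of $(b_\mu)$ is $\lesssim M\sum_RR\kappa(R)\lesssim M$.
  Finally $\sum\ell(v_\mu)\le\ell(v)$. Thus $\sum b_\mu^2\lesssim M^2$.

  To estimate $d_\mu$ we consider
  \begin{equation*}
    E_\mu(r)=\|w_\mu\|^2+\langle(\lambda-r^{-2}L)v_\mu,v_\mu\rangle .
  \end{equation*}
  In this expression $L$ may be replaced by the bounded operator
  $\tilde L=L\,\eta(\sqrt L/2\mu)$. Lemma \ref{lem:sphere}(i) gives
  $\|\tilde L'\|\lesssim\mu/r$, and $\mu\|v_\mu\|^2\lesssim\ell(v_\mu)$.
  Hence by \eqref{eq:systemmu}
  \begin{equation}\label{eq:Emu}
  \begin{split}
    E_\mu'={}&2\re\langle\tilde s_\mu-i\ep v_\mu-Q_\mu g,w_\mu\rangle\\
    &+2\re\langle(\lambda-r^{-2}L)v_\mu,s_\mu\rangle
    +O\bigl(r^{-3}\ell(v_\mu)\bigr).
  \end{split}
  \end{equation}
  For $r\ge\mu$ we have $\|(\lambda-r^{-2}L)v_\mu\|\lesssim\|v_\mu\|$.

  We first bound $E_\mu$ from above on $[\mu,2\mu]$. There
  $r^{-2}L\ge1/16\ge\lambda$ on the range of $Q_\mu$, and
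  $\|s_\mu\|+\|\tilde s_\mu\|\lesssim\mu^{-1}\EE^{1/2}$. So
  \eqref{eq:systemmu} gives
  \begin{equation*}
    E_\mu\le\|w_\mu\|^2+\langle(r^{-2}L-\lambda)v_\mu,v_\mu\rangle
    \le\bigl(\re\langle w_\mu,v_\mu\rangle\bigr)'
    +C\bigl(\mu^{-1}\EE+\|g\|\EE^{1/2}\bigr).
  \end{equation*}
  Multiplying by $\theta_\mu$, integrating by parts and using
  \eqref{eq:known}, we get
  \begin{equation}\label{eq:start}
    \int\theta_\mu E_\mu\,dr\le C\mu^{-1/2}M^2 .
  \end{equation}

  Now let $R=R_\mu$ attain the maximum in the definition of $d_\mu$, and
  put
  \begin{equation*}
    \xi_\mu(r)=\int_0^r\bigl(\theta_\mu-R^{-1}\mathbf 1_{[R,2R]}\bigr)ds .
  \end{equation*}
  This function is supported in $[\mu,2\mu^5]$, with $|\xi_\mu|\le1$ and
  $|\xi_\mu'|\lesssim1/r$. By \eqref{eq:Emu} and \eqref{eq:start},
  \begin{align*}
    \lambda_0d_\mu^2&\le\frac1R\int_R^{2R}E_\mu\,dr+2b_\mu^2
    =\int\theta_\mu E_\mu\,dr+\int\xi_\mu E_\mu'\,dr+2b_\mu^2\\
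    &\le C\Bigl(\mu^{-1/2}M^2+b_\mu^2+b_\mu d_\mu
    +|\ep|\int_1^\infty\|v_\mu\|\|w_\mu\|dr\Bigr)
    -2\re\int\langle g,\xi_\mu Q_\mu^2w\rangle dr .
  \end{align*}
  We absorb $b_\mu d_\mu$ and sum over $2\le\mu\le\mu_0$, obtaining
  \begin{equation*}
    \sum_{2\le\mu\le\mu_0}d_\mu^2\lesssim M^2+\Bigl|\int\langle g,Tw\rangle dr\Bigr|,
    \qquad T(r)=\sum_{2\le\mu\le\mu_0}\xi_\mu(r)Q_\mu^2 .
  \end{equation*}
  Uniformly in $r$ and $\mu_0$, the operator $T(r)$ is a Mikhlin
  multiplier of $L(r)$, so $\|Tv\|_S\lesssim\|u\|_S$. It has compact
  support in $r\ge2$, and $\|T'\|\lesssim1/r$ by \eqref{eq:Qprime}. We
  write $Tw=(Tv)'-T'v-iT\alpha v$ and integrate by parts:
  \begin{equation*}
    \Bigl|\int\langle g,Tw\rangle dr\Bigr|
    \lesssim\|\mathbf 1_{r>1}g'\|_{S'}\|Tv\|_S
    +\int_1^\infty\|g\|\frac{\|v\|}r\,dr
    \lesssim\|F\|_N\|u\|_S+M^2\lesssim M^2 .
  \end{equation*}
  Letting $\mu_0\to\infty$ concludes the proof.
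\end{proof}

Pieces which carry a power gain will be estimated by Sobolev embedding.

\begin{lemma}\label{lem:bern}
  Let $R\ge\mu\ge1$. For $R\le r\le2R$ let $T(r)$ be a measurable family
  of operators on $L^2(\Sp)$ such that
  $\|(1+\mu^{-2}L_{a(r)})^{1/2}T(r)\|_{L^2\to L^2}\le D$ for some bounded
  real fields $a(r)$. Then
  \begin{equation*}
    \|\mathbf 1_{[R,2R]}Tv\|_S\lesssim D\,\mu^{2/3}R^{-1/6}M .
  \end{equation*}
\end{lemma}

\begin{proof}
  Let $p\ge2$ be such that $\vartheta=(n-1)(\frac12-\frac1p)<1$. By the
  diamagnetic and Gagliardo--Nirenberg inequalities on $\Sp$, $T(r)$
  maps $L^2$ to $L^p$ with norm $\lesssim D\mu^\vartheta$. Hence, at a
  fixed time,
  \begin{align*}
    \|r^{-\frac{n-1}2}Tv\|_{L^p(R\le|x|\le2R)}
    &\lesssim D(\mu/R)^\vartheta\|v\|_{L^p([R,2R];L^2(\Sp))}\\
    &\lesssim D(\mu/R)^\vartheta\|v\|_{H^1([R,2R];L^2(\Sp))}.
  \end{align*}
  For $p=2^*$ we have $\vartheta=1-\frac1n\in[\frac23,1)$. Interpolating
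  between two exponents on either side of $2^*$, we get the same bound
  for the $L^{2^*,2}$ norm. By \eqref{eq:known}, the $L^2_t$ norm of the
  last factor is $\lesssim R^{1/2}M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:core}]
  By Sobolev embedding,
  $\|\mathbf 1_{r\le2}u\|_S\lesssim\|u\|_X\lesssim M$. For $r\ge2$ we split
  \begin{equation}\label{eq:split}
    v=\Pi v+\sum_{\mu\ge2}\chi_\mu v_\mu
    +\sum_{\mu\ge1}\bigl(1-\eta(r/\mu^5)\bigr)Q_\mu v,
  \end{equation}
  where
  \begin{equation*}
    \Pi=\chi\sum_{\mu\ge2}\eta(r/\mu)Q_\mu,\qquad
    \chi_\mu=\eta(r/\mu^5)-\eta(r/\mu).
  \end{equation*}

  \emph{The last term.} By Lemma \ref{lem:bern}, its $S$ norm is
  \begin{equation*}
    \lesssim M\sum_\mu\sum_{R\ge\mu^5}\mu^{2/3}R^{-1/6}
    \lesssim M\sum_\mu\mu^{-1/6}\lesssim M .
  \end{equation*}

  \emph{The first term.} This is the classically forbidden region. The
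  operator $\Pi$ commutes with $L$ and satisfies $0\le\Pi\le1$ and, by
  \eqref{eq:Qprime}, $\|\Pi'\|\lesssim1/r$. On its range
  $r^{-2}L\ge1/16\ge2\lambda$. Put $y=\Pi v$. We test the second equation
  in \eqref{eq:system} with $\Pi y$, and use
  \begin{equation*}
    \langle w,(\Pi y)'\rangle
    =\langle\Pi'w,y\rangle+\langle y'-\Pi'v-i\Pi\alpha v,y'\rangle .
  \end{equation*}
  Taking real parts, and recalling \eqref{eq:e} and $\kappa\le1/r$, we find
  \begin{multline*}
    \int_1^\infty\bigl(\|y'\|^2+r^{-2}\ell(y)-\langle\lambda y,y\rangle\bigr)dr\\
    \lesssim\int_1^\infty\bigl(\|g\|+r^{-1}\EE^{1/2}\bigr)
    \bigl(\|y\|^2+\|y'\|^2+r^{-2}\ell(y)\bigr)^{1/2}dr .
  \end{multline*}
  The left side dominates
  $\int(\|y\|^2+\|y'\|^2+r^{-2}\ell(y))dr$. This integral is therefore
  $\lesssim M^2$ by \eqref{eq:known}, and the diamagnetic and Sobolev
  inequalities give $\|y\|_S\lesssim M$.

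  \emph{The middle term.} Since
  $v_\mu=(Q_{\mu/2}+Q_\mu+Q_{2\mu})v_\mu$, \eqref{eq:LP} gives
  $\|\sum\chi_\mu v_\mu\|_S^2\lesssim\sum\|\chi_\mu v_\mu\|_S^2$. By
  \eqref{eq:LP} and Lemma \ref{lem:flux}, it is thus sufficient to prove
  \begin{equation}\label{eq:piece}
    \|\chi_\mu v_\mu\|_S\lesssim\|Q_\mu g\|_{S'}+b_\mu+d_\mu
    +M\mu^{-1/2}\log\mu .
  \end{equation}

  Fix $\mu\ge2$, and replace the gauge $\Phi_1$ by $\Phi_\mu$. This
  multiplies $v,w,g,e$ by a unimodular Lipschitz function of $\omega$
  alone, and conjugates $L$ and $Q_\mu$ by the same function. The system
  \eqref{eq:systemmu} and all the norms in \eqref{eq:known} and
  \eqref{eq:piece} are unchanged. We may therefore assume that
  \begin{equation}\label{eq:newgauge}
    L(r)=L_{a_\mu(r)},\qquad
    \|a_\mu(r)\|_{L^\infty}\lesssim1+\log(r/\mu)\quad(r\ge\mu).
  \end{equation}
  Let $P=\eta(\sqrt{L_0}/2\mu)$, where $L_0=-\Delta_{\Sp}$. Let $Q_\mu^0$
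  be defined like $Q_\mu$, with $L_0$ in place of $L$. Then
  $(1-P)Q_\mu=(1-P)(Q_\mu-Q_\mu^0)$. By Lemma \ref{lem:sphere}(i) and
  \eqref{eq:newgauge}, Lemma \ref{lem:bern} applies to
  $T=\chi_\mu(1-P)Q_\mu$, with $a=0$ and $D\lesssim\mu^{-1}\log\mu$.
  Summing over $R\ge\mu$ we get
  \begin{equation}\label{eq:tail}
    \|\chi_\mu(1-P)v_\mu\|_S\lesssim M\mu^{-1/2}\log\mu .
  \end{equation}

  It remains to estimate $Y=\chi_\mu Pv_\mu$. By \eqref{eq:systemmu} it
  solves the free equation
  \begin{equation}\label{eq:Y}
    -Y''+r^{-2}(L_0+c_n)Y-zY=\chi_\mu PQ_\mu g+f_0-f_1',
  \end{equation}
  where
  \begin{align*}
    f_0&=r^{-2}\chi_\mu P(L_0-L+c_n)v_\mu-\chi_\mu'Pw_\mu-\chi_\mu P\tilde s_\mu,\\
    f_1&=\chi_\mu'Pv_\mu+\chi_\mu Ps_\mu .
  \end{align*}
  The function $\chi_\mu'$ is $O(1/r)$ and is supported in
  $[\mu,2\mu]\cup[\mu^5,2\mu^5]$. The terms containing it therefore have
  $\|\cdot\|_{(\mu)}$ norm $\lesssim d_\mu$. By \eqref{eq:formdiff} and
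  \eqref{eq:newgauge},
  \begin{equation*}
    \|P(L_0-L+c_n)v_\mu\|\lesssim\mu\bigl(1+\log(r/\mu)\bigr)\|v_\mu\| .
  \end{equation*}
  Altogether,
  \begin{equation*}
    \|f_0\|_{(\mu)}+\|f_1\|_{(\mu)}
    \lesssim b_\mu+d_\mu+d_\mu\sum_{R\ge\mu}\frac\mu R\Bigl(1+\log\frac R\mu\Bigr)
    \lesssim b_\mu+d_\mu .
  \end{equation*}
  For localized $\phi\in L^2H^1$ and $\tilde\phi=r^{(n-1)/2}\phi$,
  Cauchy--Schwarz on each shell gives
  \begin{equation*}
    \Bigl|\int\bigl(\langle f_0,\tilde\phi\rangle
    +\langle f_1,\tilde\phi'\rangle\bigr)dr\Bigr|
    \lesssim(b_\mu+d_\mu)\|\phi\|_X .
  \end{equation*}
  Moreover $P$ is bounded on $S'$, uniformly in $\mu$. By \eqref{eq:Y},
  Lemma \ref{lem:free} applies to $U=r^{-(n-1)/2}Y$ and yields
  $\|Y\|_S\lesssim\|Q_\mu g\|_{S'}+b_\mu+d_\mu$. With \eqref{eq:tail} this
  proves \eqref{eq:piece}.

  All the terms of \eqref{eq:split} are now estimated, and
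  $\|u\|_S\lesssim M$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  We claim that for all $\ep\ne0$ and $G\in S'\cap L^2L^2$,
  \begin{equation}\label{eq:final}
    \|(H-z)^{-1}G\|_S\lesssim\|G\|_{S'} .
  \end{equation}
  If $G$ is localized and $|\ep|\le1$, this follows from
  \eqref{eq:resid}, Lemma \ref{lem:N} and Proposition \ref{pro:core}.
  Suppose next that $G$ is localized and $|\ep|>1$, or that
  $G=\mathbf 1_{(-\infty,0]}(\lambda)G$. Then \eqref{eq:energy} and
  \eqref{eq:coercive} show that $u=(H-z)^{-1}G$ satisfies
  \begin{equation*}
    \|u\|_S^2\lesssim\int h(u)\,dt\lesssim|(G,u)|\lesssim\|G\|_{S'}\|u\|_S ,
  \end{equation*}
  and \eqref{eq:final} holds again.

  The rescaled potentials $sA(sx)$, $s^2V(sx)$ satisfy our assumptions
  with constants $3K$ and $\delta$, for every $s>0$. The estimate
  \eqref{eq:final} is invariant under the corresponding parabolic
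  scaling. It therefore holds for $G=\mathbf 1_{2^jI}(\lambda)G$,
  uniformly in $j\in\Z$ and $\ep\ne0$. These projections commute with
  $(H-z)^{-1}$, so the time frequency version of \eqref{eq:LP} gives
  \eqref{eq:final} in general.

  Now take $G$ with compact support in time and let $\ep\to0^\pm$ in
  \eqref{eq:retarded}. By Fatou's lemma and density, the retarded and
  advanced Duhamel operators of $H$ are bounded from $S'$ to $S$. This
  proves \eqref{eq:double}. The sum of the two operators is $TT^*$, where
  $Tf=e^{-itH}f$, and hence $T:L^2\to S$ is bounded. By unitarity,
  Minkowski's inequality and duality, the operator in \eqref{eq:double}
  then maps each of $L^1L^2$ and $S'$ into each of $L^\infty L^2$ and
  $S$. Interpolation gives \eqref{eq:strichartz}.
\end{proof}

\section{Proof of Corollary \ref{cor:field} and Proposition \ref{pro:sharp}}
\label{sec:last}

\begin{proof}[Proof of Corollary \ref{cor:field}]
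  The diamagnetic and Hardy inequalities give \eqref{ass:hardy}, so we
  only need a gauge in which $|A|\lesssim|x|^{-1}$. Let
  $\alpha=A\cdot\omega$, $a=r(A-\alpha\omega)$ and $\mathsf b=rB_\tau[A]$,
  and let $\bar\alpha(r)$ be the mean of $\alpha$ over $\Sp$. With
  $\Delta_\omega^{-1}$ acting on distributions of mean zero, put
  \begin{equation*}
    \Theta=\Delta_\omega^{-1}\dive_\omega a+\int_1^r\bar\alpha\,ds .
  \end{equation*}
  By \eqref{eq:polarB},
  $\alpha-\partial_r\Theta=-\Delta_\omega^{-1}\dive_\omega\mathsf b$. This
  is $O(K/r)$, because $\Delta_\omega^{-1}\dive_\omega$ has an integrable
  kernel. The $1$-form $a-\nabla_\omega\Theta$ on $\Sp$ is coclosed. Its
  differential is the restriction of $r^2B$, which is $O(K)$. Since
  $n\ge3$, the sphere has no nonzero harmonic $1$-forms. The $W^{1,p}$
  elliptic estimate with $p>n-1$ therefore gives
  $|a-\nabla_\omega\Theta|\lesssim K$.

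  Thus $\Theta$ is locally Lipschitz, and $A_c=A-\nabla\Theta$ satisfies
  \eqref{ass:crit} with a larger constant. Multiplication by
  $e^{i\Theta}$ preserves the Lipschitz functions with compact support
  in $\R^n\setminus\{0\}$, which are a form core for both operators. It
  intertwines the two operators and preserves the norms in Theorem
  \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:sharp}]
  (i) Let $f\in C_c^\infty(\R^n\setminus\{0\})$, $g=|x|^{-2}f$ and $b>0$,
  and take $F=\mathbf 1_{[0,T]}(t)e^{ibt}g$. For $0\le t\le T$,
  \begin{equation*}
    \int_0^te^{-i(t-s)H}F(s)\,ds=-i\,(e^{ibt}-e^{-itH})(H+b)^{-1}g .
  \end{equation*}
  We pair this with $F$, divide by $T$ and let $T\to\infty$. Since
  $T^{-1}\int_0^Te^{-it(H+b)}dt\to0$, \eqref{eq:double} implies
  \begin{equation*}
    \|(H+b)^{-1/2}g\|_{L^2}^2\le C\|g\|_{L^{2_*,2}}^2
    \le C\||x|^{-1}f\|_{L^2}^2 ,
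  \end{equation*}
  with $C$ independent of $b$. Consequently
  \begin{equation*}
    \||x|^{-1}f\|_{L^2}^2=(f,g)_{L^2}
    \le C\bigl(h(f)+b\|f\|_{L^2}^2\bigr)^{1/2}\||x|^{-1}f\|_{L^2},
  \end{equation*}
  and \eqref{ass:hardy} follows as $b\to0$.

  (ii) Let $A_\infty(x)=(-x_2,x_1,-x_4,x_3,\dots)$, with last component
  zero if $n$ is odd, and let $H_\infty=-\nabla_{A_\infty}^2$. For even
  $n$, the Gaussian $f=e^{-|x|^2/2}$ is an eigenfunction of $H_\infty$.
  For odd $n$ it disperses in the last variable only, so that
  \begin{equation*}
    \|e^{-itH_\infty}f\|_{L^q}\simeq(1+|t|)^{-(\frac12-\frac1q)}
    =(1+|t|)^{-\frac2{np}} .
  \end{equation*}
  In both cases $e^{-itH_\infty}f\notin L^pL^q$ for admissible couples
  with $p<\infty$. Now put
  \begin{equation*}
    A(x)=\sum_{k\ge1}\rho_k^{-2}\,
    \eta\Bigl(\frac{|x-y_k|}{k\rho_k}\Bigr)A_\infty(x-y_k),
    \qquad|y_k|=4k\rho_k .
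  \end{equation*}
  The $k$-th term is supported in $2k\rho_k\le|x|\le6k\rho_k$, and
  contributes at most $Ck^2$ to $|x||A|+|x|^2|DA|$. We let $\rho_k$ grow
  so fast that these shells are disjoint and $\Omega\ge Ck^2$ on the
  $k$-th one.

  The rescaled potential $\rho_kA(y_k+\rho_kx)$ equals $A_\infty(x)$ for
  $|x|\le k$. The corresponding operators $H_k$ thus agree with
  $H_\infty$ on any given test function when $k$ is large. Test functions
  are a core for $H_\infty$ \cite{LS}, so $H_k\to H_\infty$ in the strong
  resolvent sense, and $e^{-itH_k}f\to e^{-itH_\infty}f$ in $L^2$ for every
  $t$. A homogeneous Strichartz estimate for $H$ would hold for each $H_k$
  with the same constant. By Fatou's lemma it would give
  $e^{-itH_\infty}f\in L^pL^q$, which is false for $p<\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} J.-M. Bouclet and H. Mizutani, Uniform resolvent and
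Strichartz estimates for Schr\"odinger equations with critical
singularities, \emph{Trans. Amer. Math. Soc.} 370 (2018).

\bibitem{Bo} J. Bourgain, Vector-valued singular integrals and the
$H^1$-BMO duality, in \emph{Probability theory and harmonic analysis},
Dekker, New York, 1986.

\bibitem{BPST} N. Burq, F. Planchon, J. Stalker and A. S.
Tahvildar-Zadeh, Strichartz estimates for the wave and Schr\"odinger
equations with potentials of critical decay, \emph{Indiana Univ. Math.
J.} 53 (2004).

\bibitem{CV} F. Cardoso and G. Vodev, Uniform estimates of the resolvent
of the Laplace--Beltrami operator on infinite volume Riemannian manifolds
II, \emph{Ann. Henri Poincar\'e} 3 (2002).

\bibitem{D} P. D'Ancona, On large potential perturbations of the
Schr\"odinger, wave and Klein--Gordon equations, \emph{Commun. Pure Appl.
Anal.} 19 (2020); arXiv:1706.04840.

\bibitem{DF} P. D'Ancona and L. Fanelli, Strichartz and smoothing
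estimates for dispersive equations with magnetic potentials, \emph{Comm.
Partial Differential Equations} 33 (2008).

\bibitem{DFVV} P. D'Ancona, L. Fanelli, L. Vega and N. Visciglia,
Endpoint Strichartz estimates for the magnetic Schr\"odinger equation,
\emph{J. Funct. Anal.} 258 (2010); arXiv:0901.4024.

\bibitem{Dat} K. Datchev, Quantitative limiting absorption principle in
the semiclassical limit, \emph{Geom. Funct. Anal.} 24 (2014).

\bibitem{Dav} E. B. Davies, \emph{Spectral theory and differential
operators}, Cambridge University Press, 1995.

\bibitem{DOS} X. T. Duong, E. M. Ouhabaz and A. Sikora, Plancherel-type
estimates and sharp spectral multipliers, \emph{J. Funct. Anal.} 196
(2002).

\bibitem{Duy} T. Duyckaerts, A singular critical potential for the
Schr\"odinger operator, \emph{Canad. Math. Bull.} 50 (2007).

\bibitem{EGS1} M. B. Erdo\u gan, M. Goldberg and W. Schlag, Strichartz
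and smoothing estimates for Schr\"odinger operators with large magnetic
potentials in $\R^3$, \emph{J. Eur. Math. Soc.} 10 (2008).

\bibitem{EGS2} M. B. Erdo\u gan, M. Goldberg and W. Schlag, Strichartz
and smoothing estimates for Schr\"odinger operators with almost critical
magnetic potentials in three and higher dimensions, \emph{Forum Math.} 21
(2009).

\bibitem{FFFP} L. Fanelli, V. Felli, M. A. Fontelos and A. Primo, Time
decay of scaling invariant electromagnetic Schr\"odinger equations on the
plane, \emph{Comm. Math. Phys.} 337 (2015).

\bibitem{FG} L. Fanelli and A. Garc\'\i a, Counterexamples to Strichartz
estimates for the magnetic Schr\"odinger equation, \emph{Commun. Contemp.
Math.} 13 (2011).

\bibitem{FV} L. Fanelli and L. Vega, Magnetic virial identities, weak
dispersion and Strichartz inequalities, \emph{Math. Ann.} 344 (2009).

\bibitem{GST} V. Georgiev, A. Stefanov and M. Tarulli,
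Smoothing-Strichartz estimates for the Schr\"odinger equation with small
magnetic potential, \emph{Discrete Contin. Dyn. Syst.} 17 (2007).

\bibitem{GV} J. Ginibre and G. Velo, Smoothing properties and retarded
estimates for some dispersive evolution equations, \emph{Comm. Math.
Phys.} 144 (1992).

\bibitem{G} M. Goldberg, Strichartz estimates for Schr\"odinger operators
with a non-smooth magnetic potential, \emph{Discrete Contin. Dyn. Syst.}
31 (2011); arXiv:0804.0034.

\bibitem{GVV} M. Goldberg, L. Vega and N. Visciglia, Counterexamples of
Strichartz inequalities for Schr\"odinger equations with repulsive
potentials, \emph{Int. Math. Res. Not.} (2006).

\bibitem{HSU} H. Hess, R. Schrader and D. A. Uhlenbrock, Kato's
inequality and the spectral distribution of Laplacians on compact
Riemannian manifolds, \emph{J. Differential Geom.} 15 (1980).

\bibitem{IK} A. D. Ionescu and C. E. Kenig, Well-posedness and local
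smoothing of solutions of Schr\"odinger equations, \emph{Math. Res.
Lett.} 12 (2005).

\bibitem{JZ} Q. Jia and J. Zhang, Strichartz estimates for the
Schr\"odinger equation in high dimensional critical electromagnetic
fields, arXiv:2412.02296.

\bibitem{KT} M. Keel and T. Tao, Endpoint Strichartz estimates,
\emph{Amer. J. Math.} 120 (1998).

\bibitem{LSV} A. Larra\'\i n-Hubach, J. Shapiro and G. Vodev, Exponential
local energy decay of solutions to the wave equation with $L^\infty$
electric and magnetic potentials, arXiv:2506.07058.

\bibitem{LS} H. Leinfelder and C. G. Simader, Schr\"odinger operators
with singular magnetic vector potentials, \emph{Math. Z.} 176 (1981).

\bibitem{LY} P. Li and S.-T. Yau, On the parabolic kernel of the
Schr\"odinger operator, \emph{Acta Math.} 156 (1986).

\bibitem{MMT} J. Marzuola, J. Metcalfe and D. Tataru, Strichartz
estimates and local smoothing estimates for asymptotically flat
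Schr\"odinger equations, \emph{J. Funct. Anal.} 255 (2008).

\bibitem{MPS} C. J. Mero\~no, L. Potenciano-Machado and M. Salo,
Resolvent estimates for the magnetic Schr\"odinger operator in dimension
$n\ge2$, arXiv:1904.00693.

\bibitem{RS} I. Rodnianski and W. Schlag, Time decay for solutions of
Schr\"odinger equations with rough and time-dependent potentials,
\emph{Invent. Math.} 155 (2004).

\bibitem{RT} I. Rodnianski and T. Tao, Effective limiting absorption
principles, and applications, \emph{Comm. Math. Phys.} 333 (2015).

\bibitem{RV} A. Ruiz and L. Vega, On local regularity of Schr\"odinger
equations, \emph{Int. Math. Res. Not.} (1993).

\bibitem{Str} R. S. Strichartz, Restrictions of Fourier transforms to
quadratic surfaces and decay of solutions of wave equations, \emph{Duke
Math. J.} 44 (1977).

\bibitem{Vo} G. Vodev, Resolvent estimates for the magnetic Schr\"odinger
operator, \emph{Anal. PDE} 7 (2014); arXiv:1402.2065.

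\end{thebibliography}

\end{document}
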